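\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Covers of Elliptic Curves and the Index of the Kontsevich--Zorich Monodromy in a Fixed Stratum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Covers of elliptic curves with one branch point move in one parameter families. Sarnak asked how often the Kontsevich--Zorich monodromy of such a family is arithmetic. We fix the genus and the ramification type and let the degree grow. In every non-hyperelliptic component of a stratum, apart from an explicit finite list in genus at most six, we prove that almost every cover with permutation group $S_d$ has arithmetic monodromy. In the odd spin components of genus at least four we prove more: the index of the monodromy group stays bounded outside a set of covers of arbitrarily small density.
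\end{abstract}

\tableofcontents

\section{Introduction}

Let $Y=Y_{g,d,\sigma}$ denote the curve parameterizing degree $d$ genus $g$ covers $\pi:X\to E$ of elliptic curves, with one branch point of ramification type $\sigma$. Our goal is to find out how large the monodromy of this family is.

Chen \cite{C} computed the slope of $Y$ in order to bound slopes of effective divisors on $\overline{\mathcal M}_g$. Bakker and Grushevsky \cite{BG} have since shown that the infimum of those slopes has order $(\log g)^{-2}$. The slope of $Y$ is governed by the degree of the Hodge bundle, and much less is known about the local system behind that bundle.

A cover is given by a pair $(\alpha,\beta)$ in $S_d$, or by a surface tiled by $d$ unit squares. The components of $Y$ correspond to the $\SL_2(\Z)$-orbits of covers \cite[Theorem 1.6]{C}. Put
$$\Lambda=\ker\big(\pi_*:H_1(X,\Z)\to H_1(E,\Z)\big).$$
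The affine group of $X$ acts on $\Lambda$ through a group $\Gamma(X)\subset\Sp(\Lambda)$, the \emph{Kontsevich--Zorich monodromy} of the component containing $X$. It is \emph{arithmetic} if it has finite index, and \emph{thin} if it is Zariski dense of infinite index. The following question is due to Sarnak, cf.\ \cite{HM,B+}.

\begin{question}
How often is $\Gamma(X)$ arithmetic?
\end{question}

In genus 2 it always is, by a result of M\"oller recorded in \cite{B+}. In general, Eskin, Filip and Wright \cite{EFW} proved that it is usually Zariski dense. Arithmeticity was established for one surface of genus 3 in \cite{HM}, for special infinite families of genus 3 in \cite{B+}, and for families of genus 4, 5 and 6 in \cite{KM}. These families have density zero. Since random subgroups of $\Sp_{2g-2}(\Z)$ are free \cite{Ao}, one could expect the typical cover to behave differently. We show that it does not.

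The form $\pi^*dz$ lies in a stratum of abelian differentials determined by $\sigma$. The components of the strata are classified in \cite{KZ}. Call a non-hyperelliptic component $\cH$ \emph{admissible} in the following cases:
\begin{itemize}
\item[(a)] some zero has odd order and $g\ge3$;
\item[(b)] the spin structure is odd and $g\ge4$;
\item[(c)] the spin structure is even and $g\ge7$.
\end{itemize}
Call $X$ an \emph{$S_d$-cover} if $\alpha$ and $\beta$ generate $S_d$. We count covers of the square torus. The $S_d$-covers make up a positive proportion of those in $\cH$, cf.\ Remark \ref{positive}.

\begin{theorem}\label{arith}
Let $\cH$ be admissible. Among the $S_d$-covers in $\cH$ of degree $d\le D$, the proportion for which $\Gamma(X)$ is arithmetic tends to $1$ as $D\to\infty$.
\end{theorem}

The known elements of $\Gamma(X)$ are multitwists whose exponents usually grow with $d$. Nevertheless the index need not grow.

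\begin{theorem}\label{index}
Let $\cH$ be as in (b), for instance $\cH^{odd}(2g-2)$ with $g\ge4$. For every $\varepsilon>0$ there is a constant $c$ such that, for all large $D$,
$$[\Sp(\Lambda):\Gamma(X)]\le c$$
for a proportion at least $1-\varepsilon$ of the $S_d$-covers in $\cH$ of degree $d\le D$.
\end{theorem}

\begin{remark}
Both theorems average over $d$, and the proofs use small prime factors of $d$. They say nothing about prime degrees, other permutation groups or the remaining components. We also do not decide whether thin examples exist.
\end{remark}

The proof has three steps. Firstly, almost every orbit contains a surface with a prescribed horizontal cylinder diagram whose widths satisfy prescribed congruences. Secondly, we shear that surface until some short saddle connections become vertical, and use the remaining twists to make the vertical direction have two cylinders. This gives transvections in explicit directions. Finally, two of those directions are orthogonal, which forces arithmeticity, and in case (b) there are enough of them to control all primes at once.

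Several ingredients come from earlier work. The use of Moore's theorem to equidistribute cylinder diagrams is from \cite{DGZZ}. Twisting cylinders of coprime widths independently goes back at least to \cite{HL}. The arithmeticity criterion is that of \cite{SV}, in the form given in \cite{BDN}. Our arguments with transvections follow the theory of vanishing lattices \cite{J}.

In section 2 we study the distribution of covers. In section 3 we construct the special surfaces and their transvections. Theorems \ref{arith} and \ref{index} are proved in sections 4 and 5. The appendix contains the proofs of two lemmas on symplectic groups.

\section{The Distribution of Covers}

In this section our surfaces carry a nonempty labelled set $Z$, consisting of the zeros and possibly some regular points. We let $\cH$ be a connected component of such a stratum. We assume that, without the regular points, it is non-hyperelliptic of genus at least 3, or is $\cH(2)$, or has genus one. Labelling the zeros does not affect the two theorems.

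\subsection{Residue Classes}

Let $V=H^1(X,Z;\Z)\cong H_1(X\setminus Z;\Z)$, of rank $n=2g+|Z|-1$. Let $R$ be the radical of the intersection form, and put $\bar V=V/R$. A square-tiled surface has periods $x+iy$ with $x,y\in V$, and $d=\ip xy$. The horizontal and vertical shears are $T(x,y)=(x+y,y)$ and $U(x,y)=(x,y+x)$.

There is a quadratic form $q:V\to\Z/2$ whose value on a simple closed curve is its winding number plus one. On a loop around a point of $Z$ it equals the order of that point. Modulo 2, $q(y)$ and $q(x)$ count the cycles of the horizontal and vertical permutations.

\begin{lemma}\label{G}
The monodromy group $G$ of $\cH$ on $V$ consists of all automorphisms that preserve the intersection form and $q$ and fix $R$ pointwise.
\end{lemma}

For $g\ge5$ this is \cite[Theorem B]{CS}. We derive the general case from \cite{GR} in the appendix.

Put $\hat V=V\otimes\hat\Z$. By strong approximation, the closure $\hat G$ of $G$ has the same description on $\hat V$. The \emph{class} of a square-tiled surface is the image of $(x,y)$ in $\Omega=\hat V^2/\hat G$. Let $m$ be the image of Haar measure on $\Omega$. A vector or pair is \emph{primitive} if it is linearly independent in $\bar V/\ell\bar V$ for every prime $\ell$.

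\begin{lemma}\label{witt}
The $\hat G$-orbit of a primitive pair is determined by $\ip xy$, $q(x)$ and $q(y)$. The orbit of a primitive vector is determined by $q(x)$.
\end{lemma}

\begin{proof}
We work over each $\Z_\ell$ and treat pairs, the case of vectors being the same. Apply Witt's theorem on $\bar V$ and correct by a homomorphism $\bar V\to R$. This gives an isometry $h$ fixing $R$ and carrying one pair to the other.

For $\ell=2$ we have $q\circ h=q+\ip v\cdot$, with $v$ orthogonal to $x$ and $y$. If $q|_R=0$, then $q(v)=0$ by comparison of Arf invariants. Otherwise we arrange $q(v)=0$ by adding an element of $R$. The transvection $\tau=1+\ip v\cdot v$ then fixes the pair and satisfies $q\circ\tau=q\circ h$. So $h\tau^{-1}$ preserves $q$.
\end{proof}

\begin{remark}\label{positive}
An $S_d$-cover of genus at least two factors through no nontrivial isogeny, and one of $\alpha,\beta$ is odd. Hence
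\begin{equation}\label{Sd}
(x,y)\text{ is primitive},\qquad (q(x),q(y))\not\equiv(d,d)\pmod2 .
\end{equation}
These conditions hold with positive density. A cover satisfying them either factors through an intermediate curve of genus at least two, which has density zero, or has a primitive permutation group. In the second case the group is $S_d$ for large $d$ by Jordan's theorem, since $[\alpha,\beta]$ moves at most $4g$ letters.
\end{remark}

\subsection{Density}

The number of square-tiled surfaces with $d\le D$ is asymptotic to a multiple of $D^n$. Rescaled by $D^{-1/2}$, they equidistribute for the finite Masur--Veech measure, cf.\ \cite{EO}. Averages can therefore be computed chart by chart. In particular, the classes equidistribute for $m$.

Fix a nonprincipal ultrafilter on the values of $D$, and take all means and densities along it. It is enough to prove our theorems for each ultrafilter. For Theorem \ref{index} this follows from Dini's theorem on the compact space of nonprincipal ultrafilters.

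For bounded real functions on square-tiled surfaces let $(f,f')$ be the mean of $ff'$. The resulting Hilbert space contains $L^2(\Omega,m)$. Let $P$ be the orthogonal projection onto this subspace. It commutes with $\SL_2(\Z)$. For $f\ge0$, the measure $Pf\cdot m$ is the limiting distribution of classes weighted by $f$.

Now fix a horizontal cylinder diagram and integer heights. This fixes $y=y_0$. The square-tiled surfaces with these data are given by the $x\in V$ that are positive on horizontal saddle connections, modulo Dehn twists in the cylinders. Those with $d\le D$ are the lattice points of an $n$-dimensional polytope dilated by $D$.

Let $\cG=\prod\cG_\ell\subset\hat V$, where each $\cG_\ell$ is nonempty, compact, open and invariant under the Dehn twists. Assume that for large $\ell$ it is defined by avoiding, modulo $\ell$, a fixed finite list of subspaces of codimension two. Let $f(X)$ be the number of presentations of $X$ as above with $x\in\cG$. This is a bounded function, which we call a \emph{horizontal family}. Vertical families are defined in the same way.

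The lattice points at which two independent linear forms share a prime factor greater than $N$ have density $O(1/N)$. So $f$ is a limit in norm of families defined by finitely many congruences. It follows that $Pf\cdot m$ is a positive multiple of the image of Haar measure on $\cG\times\{y_0\}$.

\subsection{Independence}

\begin{proposition}\label{indep}
Let $f$ be a horizontal family and $\cB$ a $U$-invariant set of square-tiled surfaces. Then $(1_\cB,f)=(P1_\cB,Pf)$. The same holds for a vertical family and a $T$-invariant set.
\end{proposition}

\begin{proof}
We may assume that $\cG$ is defined modulo $M_0\geq3$. Fix $k\ne0$ and a multiple $M$ of $kM_0$. Let $\cH(M)$ be the connected cover on which $V/MV$ is trivialized, and let $P_M$ be the projection onto functions of the class modulo $M$.

We first show that $f$ is equidistributed on $\cH(M)$ within each residue $(x,y)\bmod M$. The limit of the rescaled counting measures weighted by $f$ is bounded by a multiple of Masur--Veech measure, and it is invariant under $T^M$. The action of $\SL_2(\mathbb R)$ on each area level is ergodic, since the Hopf argument applies to connected finite covers, cf.\ \cite{Ma,Ve}. By Moore's theorem $T^M$ is ergodic as well. So the density of the limit depends only on the area. Counting in the polytope shows that the mass of $\{\text{area}\le s\}$ is proportional to $s^n$. The density is therefore constant, and is given by $P_Mf$.

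If $x$ varies in a convex period chart while $y$ stays fixed, the horizontal cylinders persist with the same diagram and heights. So in a small chart $f$ depends only on $y$ and $x\bmod M_0$. Likewise $f\circ U^k$ depends only on $y'=y+kx$ and $x\bmod M_0$.

Take a small box that is a product in the coordinates $(y,y')$, and fix $y$ and $y'$ modulo $M$. This fixes $x\bmod M_0$, and $y,y'$ now range independently. The mean of $f\cdot(f\circ U^k)$ over these points is thus the product of the two means. By the previous two paragraphs, $P_Mf$ is constant on these points and is the limit of the first mean. Summing over residues and boxes gives
$$(f-P_Mf,\ f\circ U^k)=0.$$
Let $M$ become more and more divisible, and put $f_0=f-Pf$. We get $(f_0,f_0\circ U^k)=0$ for all $k\ne0$. By Bessel's inequality, $f_0$ is orthogonal to every $U$-invariant function.
\end{proof}

\section{Square-Tiled Surfaces with Seams}

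From now on $\cH$ is admissible.

\subsection{The Diagram}

To \emph{insert a cylinder} along a horizontal arc $I_j$ of length $w_j$, we cut along $I_j$ and glue in $I_j\times[0,h_j]$ with its two vertical sides identified. We call the cylinder $C_j$, its core $\gamma_j$, and the identified side its \emph{seam} $s_j$. We then twist the cylinder, so that $s_j$ has holonomy $(t_j,h_j)$.

An insertion along an arc from a point of order $\mu$ to a regular point merges them into a zero of order $\mu+2$. So a \emph{chain} of $k$ consecutive arcs raises the order of its starting point by $2k$. Inserting a \emph{pair} of cylinders along complementary arcs $[0,w]$ and $[w,W]$ of a regular closed leaf creates two simple zeros, one below the pair and one above it.

We start from a \emph{base} surface, made of horizontal cylinders of width $W$ that we call \emph{rows}. Let $\mu_i$ be the orders of the zeros in $\cH$, and let $2a$ of them be odd.

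In cases (a) and (b) the base is a torus with $\max(a,1)$ rows. In case (a) we insert a pair along each of the $a$ circles bounding the rows. We raise each simple zero to its required odd order by a chain that starts at $0$ and lies inside $[0,w)$, below or above the pair. We create the even zeros by further chains, separated by gaps and starting at regular points. These lie below the first cylinder of the first pair in case (a), and on the only circle in case (b). The total number of arcs in chains is $b=g-1-a$.

In case (c) choose $0\le b_i\le\mu_i/2$ with $\sum b_i=3$, and with some $b_i\ge2$ unless all $\mu_i=2$. The base is a one-cylinder surface in the non-hyperelliptic even component with orders $\mu_i-2b_i$. It exists by \cite{KZ}, because its genus is $g-3\ge4$. From the $i$-th marked point we lay a chain of $b_i$ arcs along a saddle connection. Here $b=3$.

\begin{lemma}
This diagram lies in $\cH$.
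\end{lemma}

\begin{proof}
The orders are correct. Suppose they are all even. A small loop around a regular endpoint in the base becomes a curve with $q=0$. Up to sign, it is homologous to the difference of the adjacent seams, or to the last seam at the end of a chain. Hence $q(s_j)=0$ for all $j$. The pairs $(\gamma_j,s_j)$ complete a symplectic basis of the base, so the spin parity is that of the base. For a torus it is odd.

In a hyperelliptic component the involution rotates each cylinder onto itself. Only the strata $\cH(2g-2)$ and $\cH(g-1,g-1)$ with $g\ge4$ need to be considered. In case (a) a cylinder of a chain has different neighbors above and below, which is impossible. In the other cases two consecutive arcs appear in the same order on both boundaries of the row, and do not fill them. This is also impossible.
\end{proof}

Mark the endpoints of all arcs on the base, and let $V_0$ be its relative cohomology lattice. We ignore the density zero set on which endpoints of upper and lower chains coincide. The surface is described by
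$$x=(x_0,(t_j))\in V_0\oplus\bigoplus_j\Z=V.$$
Let $\gamma_0$ be the core of a row. Fix a cycle $\delta$ on the base crossing each row once, which avoids the arcs if $a=0$, and put $t=x_0(\delta)$.

Let $J$ be the set of all inserted cylinders. In case (b) we also allow any subset. Let $X^J$ be the surface obtained by omitting the insertions in $J$ and keeping their endpoints marked. Its stratum satisfies the assumptions of section 2, and its lattice has rank $n-|J|$.

A \emph{pattern} is a pair $(J,B)$, where $B$ is a set of endpoints that are regular points of $X^J$, such that
$$u=\sum_j\big(1_B(\text{right end of }I_j)-1_B(\text{left end of }I_j)\big)s_j$$
is nonzero. Let $\rho_B$ be the relative cohomology class given by the coboundary of $1_B$.

There are always two patterns with $J$ the full set and, after renumbering,
\begin{equation}\label{two}
u=s_1-s_2,\qquad u'=s_3\ \text{ if } b>0,\qquad u'=s_3-s_4\ \text{ if } b=0.
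\end{equation}
For $u$ take the first pair if $a>0$. Otherwise take two successive arcs, in the same chain if possible. In both cases $B$ consists of the right end of $I_1$ and the left end of $I_2$, which may coincide. For $u'$ take the right end of a third arc that terminates a chain, or the point $w$ of the second pair if $b=0$. The bounds on $g$ leave enough arcs for this.

\subsection{Congruence Conditions}

Fix a finite list of patterns, containing those in (\ref{two}). Assign to them distinct primes $p>2g$, with product $Q$, and prescribe a parity for $d$. We impose the following conditions on $x$.
\begin{enumerate}
\item For the prime $p$ of a pattern, $x\equiv(\rho_B,0)\pmod p$, and $p^2$ divides neither $t$ nor any $w_j$.
\item An odd prime $\ell\nmid Q$ divides at most one of $W$ and the $w_j$, and it does not divide both $W$ and $t$.
\item $x$ lies in one class modulo 2, in which $t$ is odd, all $t_j$ are even, $q(x)=1$, and the widths have the parities given below.
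\end{enumerate}
The first row has height $\eta\in\{1,2\}$ and the other rows have height 1. Their total height is $L\le g$, and $d=LW+\sum h_jw_j$.

If $a=0$, take all $h_j=Q$, and take $W$ and all $w_j$ with $j>1$ odd. Choose $\eta$ so that $q(y_0)=0$, and the parity of $w_1$ so that $d$ has the prescribed parity.

If $a>0$, take $W$ even and all $w_j$ odd. Put $h_j=Q$, except that $h_3=\kappa Q$, and $h_4=2\kappa Q$ when $b=0$. Choose $\kappa\in\{1,2\}$ to give $d$ the prescribed parity. If $d$ is odd, choose $\eta$ so that $q(y_0)=0$. If $d$ is even, choose it so that $y_0$ is odd on some cycle crossing each row once.

Condition 3 can be met. With zero twists $t_j$, the vertical leaves of $X$, of $X^J$ and of the base correspond bijectively. So $q$ takes the same value on all three whenever the $t_j$ are even. On a torus this value is 1, because $t$ is odd. In case (c) we can adjust it by a class vanishing on $\gamma_0$, $\delta$ and the arcs, since $q$ is nondegenerate on the orthogonal complement of $\gamma_0$ and $\delta$.

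Saturate conditions 1 and 3 under Dehn twists, and let $f$ be the resulting horizontal family. We call its members \emph{good}. By the Chinese remainder theorem, each has a presentation satisfying the conditions as written.

\begin{proposition}\label{transfer}
Let $\cB_1\supset\cB_2\supset\cdots$ be $\SL_2(\Z)$-invariant sets of $S_d$-covers. If $(1_{\cB_i},f)\to0$ for every choice of primes and parity, then the density of $\cB_i$ tends to $0$.
\end{proposition}

\begin{proof}
Every pair $(x,y_0)$ with $x\in\cG$ satisfies (\ref{Sd}). Indeed $y_0$ is nonzero in $\bar V/\ell\bar V$. For odd $\ell\nmid Q$ this is seen on $u'$, for $\ell\mid Q$ on a cycle crossing each row once, and for $\ell=2$ it follows from our choices. Moreover $y_0$ vanishes on all horizontal cores, while $x$ is nonzero modulo $\ell$ on one of them. The condition on $q$ was built in.

We claim that the image of Haar measure on $\cG$ under $x\mapsto\ip x{y_0}$ has positive density at almost every $d\in Q\hat\Z$ of the prescribed parity. This density is a product of local densities, and each of them is positive:
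\begin{itemize}
\item At 2 this holds because $y_0$ is primitive.
\item At $p\mid Q$, the value of $d$ modulo $p^2$ fixes $W/p$ modulo $p$. The forms $t,w_j$ are not proportional to $W$, and there are fewer than $p$ of them, so condition 1 can be satisfied.
\item At other $\ell$, take $W\equiv2$ and all $w_j\equiv1$, except for $w_3$ and, if $b=0$, $w_4=W-w_3$. As $w_3$ varies, $d$ takes every value.
\end{itemize}
For large $\ell$ the local density is $1-O(\ell^{-2})$ if $\ell\nmid d$, and $1-O(\ell^{-1})$ otherwise. Since $\sum_{\ell\mid d}1/\ell$ is finite almost surely, the claim follows.

On primitive classes, the image of $m$ under $d$ is absolutely continuous, by Fubini's theorem. So Lemma \ref{witt} shows that $Pf>0$ at almost every primitive class with $Q\mid d$ and with the same values of $d$, $q(x)$, $q(y)$ modulo 2 as the good surfaces.

The functions $P1_{\cB_i}$ decrease to an $\SL_2(\Z)$-invariant function $\phi\ge0$, supported on the closed set (\ref{Sd}). Proposition \ref{indep} gives $\phi\,Pf=0$. For each parity of $d$, the group $\SL_2(\Z)$ permutes the three values of $(q(x),q(y))$ allowed in (\ref{Sd}) transitively. Hence $\phi=0$ almost everywhere on $\{Q\mid d\}$. Almost every $d\in\hat\Z$ is divisible by infinitely many primes, so varying $Q$ gives $\phi=0$.
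\end{proof}

\subsection{Transvections}

Let $v\mapsto\bar v$ be the orthogonal projection from $H_1(X,\mathbb Q)$ to $\Lambda\otimes\mathbb Q$. Write $\tau(v,c)=1+c\ip v\cdot v$.

Fix a pattern $(J,B)$ with prime $p$. In the stratum of $X^J$, take a square-tiled surface made of one vertical cylinder of width 1. Stretch it horizontally by $p$, and move the points of $B$ one unit to the right. The result has two vertical cylinders, of widths $1$ and $p-1$, separated on one side by a closed leaf through $B$. Let $F'$ be the set of all square-tiled surfaces with this vertical diagram and these widths.

For a good surface $X$, call $k\in\Z$ \emph{straight} if $t_j+kh_j\equiv0\pmod{w_j}$ for all $j\in J$. Then $T^kX$ has a vertical seam in each of these cylinders. On $X$ that seam has class
\begin{equation}\label{seam}
s_j(k)=s_j-\frac{t_j+kh_j}{w_j}\,\gamma_j.
\end{equation}
Define $u(k)$ accordingly. Call a straight $k$ \emph{special} if $T^kX^J\in F'$. Put $w_j'=w_j/\gcd(w_j,Q)$ and $K_J=\prod_{j\in J}w_j'$.

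\begin{proposition}\label{special}
(i) If $k$ is special, then $\Gamma(X)$ contains $\tau(\bar u(k),(p-1)d)$. If $y_0(u)=0$, then $u(k)\in\Lambda$ and $\Gamma(X)$ contains $\tau(u(k),p-1)$.

(ii) Outside a set whose density tends to $0$ as $N\to\infty$, every good surface has two special integers differing by $\nu K_J$ with $1\le\nu\le N$.
\end{proposition}

\begin{proof}
(i) The two vertical cylinders of $T^kX^J$ give vertical cylinders of $T^kX$. Let $A,A'$ be their cores and $c,c'$ their circumferences. Push $A$ and $A'$ toward the leaf through $B$ from the two sides. The limits agree, except that $A$ follows the seams of the arcs ending in $B$ and $A'$ follows those of the arcs starting there. So $A-A'=u(k)$.

The class $A+(p-1)A'$ is Poincar\'e dual, up to sign, to the real part of the form, so it projects to zero. Hence
$$\bar A=\frac{p-1}{p}\,\bar u(k),\qquad \bar A'=-\frac1p\,\bar u(k).$$
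The vertical shear by $cc'$ twists the two cylinders $c'$ and $(p-1)c$ times. Since $c+(p-1)c'=d$, it acts on $\Lambda$ as $\tau(\bar u(k),\pm(p-1)d/p^2)$. If $y_0(u)=0$, then $c=c'$, and the shear by $c$ acts as $\tau(u(k),\pm(p-1)/p)$. Now take powers.

(ii) By our conditions $\gcd(w_j,h_j)=\gcd(w_j,Q)$ divides $t_j$. The $w_j'$ are pairwise coprime and prime to $QW$. So the straight integers form one class modulo $K_J$, and $K_J$ is prime to all widths of $X^J$. As $k$ runs over this class, $T^kX^J$ runs periodically through the whole $T$-orbit of $X^J$.

Let $\cB_N$ be the set of surfaces in the stratum of $X^J$ for which less than $1/N$ of the $T$-orbit lies in $F'$. The conclusion holds whenever $X^J\notin\cB_N$. Each $X^J$ comes from $O(D^{|J|})$ good surfaces with $d\le D$. So it is enough to show that the density of the $X^J$ lying in $\cB_N$ tends to zero.

Let $f'$ be the vertical family defined by $F'$. By Lemma \ref{witt}, $Pf'$ is a positive constant on the compact set
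$$\Omega_0=\{x=\rho_B+px_1:\ x_1\text{ primitive},\ q(x_1)=1\},$$
where $y$ is arbitrary. We have $(1_{\cB_N},f')=O(1/N)$. By Proposition \ref{indep}, the decreasing limit of $P1_{\cB_N}$ vanishes on $\Omega_0$. This limit is $T$-invariant, so by continuity it also vanishes on $T^{-\theta}\Omega_0$ for every $\theta\in\hat\Z$.

Let $\theta$ have component 1 at the primes dividing $Q/p$, and 0 at all other primes. Let $(x^J,y^J)$ be the periods of $X^J$. By condition 1,
$$x_1=(x^J+\theta y^J-\rho_B)/p$$
is integral. Its values on $\gamma_0$ and $\delta$ are $W/p$ and $(t+\theta L)/p$. These are never both divisible by a prime, so $x_1$ is primitive. Also $q(\rho_B)=0$, because $B$ consists of regular points, and so $q(x_1)=1$. Thus the class of every $X^J$ lies in $T^{-\theta}\Omega_0$. The density in question is at most the integral of $P1_{\cB_N}$ over this compact set, which tends to zero.
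\end{proof}

\section{The Global Monodromy of $Y$}

We use the following two results.

\begin{theorem}[{\cite[Theorems 1.1--1.3]{EFW}}]\label{dense}
Outside a finite union of proper affine invariant submanifolds of $\cH$, every square-tiled surface has Zariski dense $\Gamma(X)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{SV}, \cite[Lemma 1]{BDN}}]\label{crit}
Let $\Lambda$ be a nondegenerate symplectic lattice of rank at least $4$. A Zariski dense subgroup of $\Sp(\Lambda)$ has finite index if it contains two nontrivial transvections whose directions are linearly independent and orthogonal.
\end{theorem}

Now we can prove Theorem \ref{arith}.

\begin{proof}
Use the patterns (\ref{two}). The exceptional set in Theorem \ref{dense} is a closed cone of measure zero, so its square-tiled surfaces have density zero. By Proposition \ref{special}, for almost every good $X$ the group $\Gamma(X)$ is Zariski dense and contains transvections along $u(k)$ and $\bar u'(k')$, for some straight $k,k'$. Note that $u(k)\in\Lambda$, since $h_1=h_2$.

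The class $u(k)$ is a difference of regular vertical leaves of $T^kX$, while $u'(k)$ is made of vertical saddle connections. So they have intersection number zero. By (\ref{seam}), $u'(k')-u'(k)$ is a combination of cores of cylinders other than $C_1,C_2$, and these are disjoint from $u(k)$. Therefore
$$\ip{u(k)}{\bar u'(k')}=\ip{u(k)}{u'(k')}=0.$$
The class $u(k)$ is nonzero, because it meets $\gamma_1$ once. The class $W\gamma_3-w_3\gamma_0\in\Lambda$ is orthogonal to $u(k)$ and pairs with $\bar u'(k')$ to give $\pm W$. So the two directions are independent, and $\Gamma(X)$ is arithmetic by Theorem \ref{crit}.

Finally apply Proposition \ref{transfer}, with every $\cB_i$ equal to the set of $S_d$-covers whose monodromy is not arithmetic.
\end{proof}

\section{The $\ell$-adic Monodromy of $Y$}

In this section we prove Theorem \ref{index}. For an alternating form over $\Z_\ell$ or $\mathbb F_\ell$, call two vectors \emph{adjacent} if their pairing is a unit. The next lemma is proved in the appendix.

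\begin{lemma}\label{local}
Let $\ell\ge7$, and let $H$ be a closed group of isometries of a free module of rank at least two over $\Z_\ell$ or $\mathbb F_\ell$, with a possibly degenerate alternating form. Suppose $H$ contains transvections with unit coefficient along a spanning set that is connected under adjacency. Then $H$ contains all transvections along vectors that are adjacent to some vector. These transvections generate a group acting transitively on pairs of vectors with pairing $1$. If the form is unimodular, they generate the symplectic group.
\end{lemma}

We are in case (b). There is one row, of height $\eta$. The cylinders $C_1,\dots,C_b$, with $b=g-1\ge3$, have height $Q$, and we number them from left to right starting at a gap. We add the following patterns to our list:
\begin{itemize}
\item $J=\{j\ge i\}$, with $B$ the endpoints from the right end of $I_i$ onward, so that $u=s_i$;
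\item $J=\{j\le i\}$, with $B$ the endpoints up to the left end of $I_i$, so that $u=-s_i$;
\item $J=\{i,i+1\}$, with $B$ the right end of $I_i$ and the left end of $I_{i+1}$, so that $u=u_i=s_i-s_{i+1}$.
\end{itemize}
Fix the primes and the parity. Consider the pairwise independent linear forms
\begin{equation}\label{forms}
W,\quad d,\quad w_i,\quad d-Qw_i,\quad w_i+w_{i+1},\quad w_1+\dots+w_b.
\end{equation}
Choose $N$, then $N_1>(N+1)Q$, then $N_2$. Outside a set of arbitrarily small density, a good surface has these properties: Proposition \ref{special}(ii) holds for all patterns; no prime $\ell>N_1$ divides two of the forms; and all forms have valuation at most $N_2$ at the primes $\ell\le N_1$. We bound the index for such a surface.

The dual lattice $\Lambda^*$ is the projection of $H_1(X,\Z)$. It carries the integral form
$$[\bar v,\bar v']=d\ip{\bar v}{\bar v'}=d\ip v{v'}-\det(\mathrm{hol}\,v,\mathrm{hol}\,v').$$
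In particular
\begin{equation}\label{pair}
[\bar\gamma_i,\bar\gamma_j]=0,\qquad[\bar\gamma_i,\bar s_j]=d\,\delta_{ij}-Qw_i.
\end{equation}
Let $H_\ell$ be the closure in $\Sp(\Lambda_\ell)$ of the group generated by all transvections in $\Gamma(X)$, where $\Lambda_\ell=\Lambda\otimes\Z_\ell$.

\subsection{Large Primes}

\begin{lemma}\label{large}
If $\ell>N_1$, then $H_\ell=\Sp(\Lambda_\ell)$.
\end{lemma}

\begin{proof}
We first apply Lemma \ref{local} to $\Lambda_\ell^*$ with the form $[\ ,\ ]$. For each $i$, one of $\prod_{j>i}w_j'$ and $\prod_{j<i}w_j'$ is a unit. By Proposition \ref{special} and (\ref{seam}), the corresponding pattern gives two transvections with unit coefficient. Their directions lie in $\bar s_i+\Z\bar\gamma_i$ and span $\Pi_i=\Z_\ell\bar s_i+\Z_\ell\bar\gamma_i$.

Choose $j$ such that $w_j$ and $d-Qw_j$ are units. By (\ref{pair}), the two directions in $\Pi_j$ are adjacent, and each of the other directions is adjacent to one of them.

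The lattice $\Lambda^*$ is generated by $\bar\gamma_0$, $\bar\delta$ and the $\bar s_i,\bar\gamma_i$. The duals of $y$ and $x$ project to zero. This puts $\bar\gamma_0$ and $W\bar\delta$ in $\sum\Pi_i$. So our directions span $\Lambda_\ell^*$ if $\ell\nmid W$.

Suppose $\ell\mid W$. Since $W$ is odd and prime to all $w_i'$, there is a $k$ that is straight for all cylinders and satisfies $t+k\eta\equiv0\pmod W$. On $T^kX$ the vertical leaves have length $\eta$ over the gaps and $\eta+Q$ over the arcs. The vertical shear by $\eta(\eta+Q)$ is a multitwist $M$ with
$$M\gamma_j=\gamma_j\pm\eta w_j\big(\delta(k)+s_j(k)\big),$$
where $\delta(k)\in\delta+\Z\gamma_0$ is the leaf over a gap. Conjugating by $M$ adds two adjacent directions spanning $M\Pi_j$. The enlarged set spans $\Lambda_\ell^*$. It is still connected, because $[\bar\gamma_i,M\bar\gamma_j]=\pm\eta(\eta+Q)w_iw_j$ is a unit for $i\ne j$.

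So Lemma \ref{local} applies. If $\ell\nmid d$, the form is unimodular and we are done.

Now let $\ell\mid d$. Since $(x,y)$ is primitive, $\Lambda$ has type $(1,\dots,1,d)$. We can write
$$\Lambda^*_\ell=\Pi\perp\Lambda_0,\qquad\Lambda_\ell=d\Pi\perp\Lambda_0,$$
where $[\ ,\ ]$ is unimodular on the plane $\Pi$ and $\ip\cdot\cdot$ is unimodular on $\Lambda_0$. The group generated by the transvections $\tau(v,d)$ just obtained is transitive on pairs with $[e,e']=1$. It acts trivially on
$$\Lambda_\ell/(d\Lambda_\ell^*+\ell\Lambda_\ell)=\Lambda_0/\ell\Lambda_0.$$
So it is enough to show $\Sp(\Lambda_0)\subset H_\ell$, and the groups $H_\ell\cap\Sp(\Lambda_0)$ and $H_\ell$ have the same image in $\Sp(\Lambda_0/\ell\Lambda_0)$. For $\ell\ge5$, a closed subgroup of $\Sp(\Lambda_0)$ that is onto modulo $\ell$ is the whole group \cite{Se}. It remains to prove that this image is everything.

Put $z_i=w_{i+1}\gamma_i-w_i\gamma_{i+1}\in\Lambda$. For each $i<b$, the third kind of pattern gives two transvections with unit coefficient for $\ip\cdot\cdot$. Their directions span the same plane as $u_i(k_i)$ and $z_i$, for some $k_i$. The $z_i$ are mutually orthogonal. The matrix $\ip{z_i}{u_j}$ is tridiagonal, with rows $(-w_{i+1},\,w_i+w_{i+1},\,-w_i)$ and determinant
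$$w_2\cdots w_{b-1}(w_1+\dots+w_b).$$
These entries and the determinant are units, since $\ell$ already divides $d$. So the $2g-4$ directions span $\Lambda_0/\ell\Lambda_0$ and are connected. Lemma \ref{local} finishes the proof.
\end{proof}

\subsection{Small Primes and the Index}

We now complete the proof of Theorem \ref{index}.

\begin{proof}
Let $\ell\le N_1$. The forms (\ref{forms}) have bounded valuation, so there are finitely many isometry types of $\Lambda_\ell$. Take the $2b$ transvections given by the first kind of pattern. Their coefficients have bounded valuation. As in Lemma \ref{large}, their directions span a sublattice of bounded index and are connected by pairings of bounded valuation.

The tuples of transvections satisfying these bounds form a compact set. Each generates a dense subgroup of an open subgroup, since the logarithms generate the symplectic Lie algebra over $\mathbb Q_\ell$. That open subgroup has an open Frattini subgroup, so nearby tuples topologically generate the same group. Hence the index of $H_\ell$ is bounded independently of $X$.

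The closure in $\Sp(\Lambda\otimes\hat\Z)$ of the powers of a transvection is the product of its $\ell$-adic closures. So the closure of $\Gamma(X)$ contains $\prod H_\ell$, which has bounded index by the above and Lemma \ref{large}. When $\Gamma(X)$ is arithmetic, it is a congruence subgroup \cite{BMS}, and so the same bound holds for $[\Sp(\Lambda):\Gamma(X)]$. By Theorem \ref{arith} this applies to almost every $S_d$-cover under consideration.

Let $\cB_c$ be the set of $S_d$-covers for which the index exceeds $c$. We have shown that $(1_{\cB_c},f)\to0$ as $c\to\infty$, for every choice of primes and parity. By Proposition \ref{transfer}, the density of $\cB_c$ tends to zero.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{G}]
Pushing a regular marked point realizes every homomorphism from $\bar V$ to the span of the loop around that point. So we may forget such points, keeping one in genus one. That case is clear, and $\cH(2)$ is due to A'Campo \cite{AC}.

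Let $g\ge3$. We use the following facts from \cite{GR}. The group $G$ contains the transvections $\tau(e_i,1)$ along a basis of $V$ with connected intersection graph and pairings $0,\pm1$. In particular the $e_i$ lie in one orbit. If all orders are even, the image $\bar G\subset\Sp(\bar V)$ is the stabilizer of $q$, and it is generated by $2g$ transvections along primitive vectors with $q=1$. Otherwise $\bar G=\Sp(\bar V)$, which is generated by the $2g+1$ Humphries transvections. In both cases the directions lie in the orbit of $\bar e_1$.

The group $\bar G$ spans $\mathrm{End}(\bar V)$. So the kernel of $G\to\bar G$ is $\mathrm{Hom}(\bar V,R_1)$ for some $R_1\subset\ker(q|_R)$, and we must prove equality.

Lift the generating directions to $Ge_1$. Together with $R_1$ they span a $G$-invariant subgroup containing all $e_i$, which is therefore $V$. So $R=R_1$ in the first case, and $R/R_1$ is cyclic in the second.

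In the second case let $z\in G$ lift $-1$. The map $1+z:V\to R/R_1$ is $G$-invariant. It therefore kills $(\tau(e_i,1)-1)V=\Z e_i$ for each $i$, so it is zero. On $R$ it is multiplication by 2. Hence $R_1$ has index at most 2 in $R$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
Let $\Delta$ be the set of vectors along which all transvections lie in $H$. The transvections along two adjacent vectors generate $\SL_2$ of their plane. So that plane lies in $\Delta$ if the two vectors do.

Order the spanning set so that each initial segment is connected, and work in the free module on it. We show by induction that every vector of an initial span that is adjacent to a vector of that span lies in $\Delta$. When a new generator $e$ is added, $\Delta$ contains $v+ce$ whenever $v$ is adjacent both to $e$ and to a vector of the previous span. So $\Delta$ contains all vectors outside two proper subspaces modulo $\ell$. Let $z$ be adjacent to some vector. By avoiding five proper affine subspaces, we find $z'$ adjacent to $z$ with $z',z-z'\in\Delta$. Then $z\in\Delta$.

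If $e,e'$ are adjacent, a transvection along $e'-e$ carries $e$ to $e'$. By passing through a common neighbor, we can therefore match the first vectors of two pairs with pairing 1. Now consider $(e,v)$ and $(e,v')$. If $v,v'$ are adjacent, the transvection carrying $v$ to $v'$ fixes $e$. Otherwise we pass through $v+e$. This proves transitivity. In the unimodular case, induction on the rank gives the whole symplectic group.
\end{proof}

\end{document}
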